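\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Open Problem}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1} (restated)\textbf{.}\itshape\ }{\par\medskip}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{^{\mathsf{T}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\EE}{\mathbf{E}}
\DeclareMathOperator{\rank}{rank}

\title{Deterministic Connectivity with $O(n^{0.976})$-Bit Messages\\ in the Distributed Sketching Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the distributed sketching model, each of the $n$ nodes of a graph sees its own neighbors and sends one message to a referee. Robinson and Tan asked whether connectivity can be decided deterministically with messages of $o(n)$ bits. The best known algorithm, due to Holm and Lolck, sends $n/3+O(\log n)$ bits per node.

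We answer the question affirmatively, with a polynomial saving: messages of $O(n^{0.976})$ bits let the referee compute the connected components of every graph without error. More generally, $O(n^{0.976}/\eps^2)$ bits suffice to approximate all cuts within a factor of $1\pm\eps$, and $O(n^{0.976}+k\log n)$ bits suffice to decide $k$-edge connectivity.

The main step is a deterministic sketch that approximates the adjacency matrix in the cut norm. No node can summarize its neighborhood accurately with respect to all $2^n$ sets of nodes. We show that a few exact counts, taken along the rows and the columns of the matrix, allow the referee to rewrite every cut query so that each node only has to be accurate on a much smaller family of sets. This family is known in advance, and a short sample of the node's neighbors represents all of it.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
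\clearpage

\section{Introduction}\label{sec:intro}

In the distributed graph sketching model of Becker et al.~\cite{BMN11}, an $n$-node graph is given to its own nodes. Every node knows the IDs of its neighbors and sends a single message, its \emph{sketch}, to a referee, who has to answer a question about the graph from the sketches alone. The cost of an algorithm is the length of the longest sketch. About $n/2$ bits per node are enough to transmit the whole graph.

For connectivity, randomness gives enormous savings. With shared randomness, the sketches of Ahn, Guha, and McGregor~\cite{AGM12} use $O(\log^3 n)$ bits, which is optimal~\cite{NY19,Yu21}. With private randomness, Holm, King, Thorup, Zamir, and Zwick~\cite{HKTZZ19} achieve $O(\sqrt n\log n)$ bits. This paper is about algorithms that use no randomness and never err.

\subsection{Deterministic Lower Bounds for Connectivity Problems}

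Assadi~\cite{Ass22} listed a polynomial lower bound for deterministic connectivity among the hard open problems of the area. Robinson and Tan~\cite{RT25} proved that deciding $k$-edge connectivity requires $\Omega(k)$ bits for super-constant $k\le\gamma\sqrt n$, where $\gamma>0$ is a constant. They later obtained a bound of $\Omega(n^{1/3})$ bits for connectivity itself~\cite{RT26}. These results exclude polylogarithmic sketches, but they do not tell us whether one can substantially improve on sending the graph.

\subsection{Sublinear Deterministic Sketches?}

The paper~\cite{RT25} ends by asking whether connectivity has a deterministic algorithm with $o(n)$-bit messages (Open Problem~3), and calls this the most fundamental open problem in the setting. It also notes that no nontrivial deterministic algorithm is known for $k$-edge connectivity. Holm and Lolck~\cite{HL26} report that the naive bound of $\lfloor n/2\rfloor$ had long been suspected to be optimal. They improve it to $n/3+3\log_2 n$, which is, to our knowledge, the best previous upper bound.

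The difficulty is easy to describe. A node can name some of its neighbors, but an adversary who knows the algorithm can try to arrange that none of the named edges crosses a given cut, even though many edges do. With a second round, the referee could announce the components found so far and ask for edges that leave them~\cite{MT16}. In a single round, a node has to commit to its sketch without knowing which of the exponentially many cuts will matter.

\subsection{Our Contributions}

We show that sublinear messages suffice, and that the saving is polynomial.

\newcommand{\thmMain}{There is a deterministic algorithm in the distributed sketching model that computes the connected components of every $n$-node graph with messages of $O(n^{0.976})$ bits.}
\begin{theorem}\label{thm:main}\thmMain\end{theorem}

The same sketches determine far more than the empty cuts. Let $\partial_G S$ denote the set of edges of $G$ with exactly one endpoint in $S$.

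\newcommand{\thmCuts}{For every $\eps\in(0,1]$, there is a deterministic algorithm with messages of $O(n^{0.976}/\eps^2)$ bits in which the referee outputs a graph $G'$ on the nodes of the input graph $G$ such that $(1-\eps)|\partial_G S|\le|\partial_{G'}S|\le(1+\eps)|\partial_G S|$ for every set $S$ of nodes.}
\begin{theorem}\label{thm:cuts}\thmCuts\end{theorem}

\newcommand{\thmK}{For every $k\ge1$, $k$-edge connectivity can be decided deterministically with messages of $O(n^{0.976}+k\log n)$ bits, and $k$-vertex connectivity with messages of $O(n^{0.976}+k\log^2 n)$ bits.}
\begin{theorem}\label{thm:k}\thmK\end{theorem}

In particular, for $k\ge n^{0.976}$ the deterministic cost of $k$-edge connectivity is below the bound of $O(k\log^3 n)$ asked for in Open Problem~2 of~\cite{RT25}. As usual in this model, we only count communication. Our algorithms use exhaustive search, both at the nodes and at the referee.

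All three theorems rest on the following approximation of the adjacency matrix in the cut norm~\cite{FK99}.

\newcommand{\thmRect}{There is a deterministic algorithm with messages of $O(n^{0.976})$ bits from which the referee can estimate, for all sets of nodes $X$ and $Y$, the number of adjacent pairs in $X\times Y$ up to an additive error of $O(n^{1.952})$.}
\begin{theorem}\label{thm:rect}\thmRect\end{theorem}

The proofs have three ingredients.
\begin{itemize}
\item \emph{Moving a query to other nodes.} Let $H$ be the difference of the adjacency matrices of two graphs with the same sketches. Each node splits the IDs into blocks of size $K\approx n^{0.024}$ and reports its number of neighbors in each block. An entry of $H$ then equals minus the sum of the other entries in its row block. Since $H$ is symmetric, the same holds for columns. One row step followed by one column step expresses $H(u,v)$ as a sum of $(K-1)^2$ entries $H(x,y)$ in other rows. We choose the blocks so that, for a typical term, the ID of $x$ agrees with that of $u$ in a prescribed half of the bit positions, and with that of $v$ in a prescribed quarter.

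\item \emph{Sampling against a small family.} After this rewriting, a typical term that node $x$ contributes to the query $(X,Y)$ depends on the membership of only about $n^{1/2}$ nodes in $X$ and about $n^{3/4}$ nodes in $Y$. So $x$ faces roughly $2^{n^{3/4}}$ possible tests instead of $2^n$. It knows its neighborhood and all of these tests, and can therefore pick a sample of $n/K$ neighbors that is accurate for every one of them. The sampling error is small enough to absorb the $K^2$ terms, which gives Theorem~\ref{thm:rect}.

\item \emph{Removing the additive error.} Additive error is harmless for cuts on which the two graphs differ in many edges. For the remaining cuts, we use linear sketches to show that the differing edges are covered by a few nodes, and that the contributions of these nodes nearly cancel.
\end{itemize}

\subsection{Additional Related Work}

The closest technique appears in the work of Parter and Tzalik~\cite{PT26} on deterministic fault-tolerant connectivity oracles. They combine approximate cut values with a gap lemma: if two graphs have the same linear sketches of $\tilde O(t)$ bits per node, and a cut of one strictly contains the same cut of the other, then the two cuts differ in $\Omega(t^2)$ edges. Our third step follows the same pattern, and Theorem~\ref{thm:main} could also be deduced from Theorem~\ref{thm:rect} and their lemma. We give a separate argument, since Theorem~\ref{thm:cuts} concerns cuts of which neither contains the other. Their cut approximations are computed by an encoder that sees the entire graph. The main new contribution of the present paper is to obtain such approximations from single neighborhoods.

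Cancelling the edges inside a set by adding up linear sketches is the idea of~\cite{AGM12}, and deterministic sparse recovery was used for connectivity in~\cite{MT16,HKTZZ19}. Two-sided sketches of sparse matrices were studied by Dasarathy et al.~\cite{DSBN13}, and Lemma~\ref{lem:code} is in the spirit of the results of Kalachev and Panteleev~\cite{KP22} on products of random codes. Lemma~\ref{lem:nsp} is the standard null space argument of compressed sensing (see~\cite{CDD09}), and our samples are $\eps$-approximations in the sense of Vapnik and Chervonenkis~\cite{VC71}. The design of the blocks was inspired by the decompositions of dense graphs into induced matchings due to Alon, Moitra, and Sudakov~\cite{AMS12}, and by the sublinear protocols of Pudl\'ak, R\"odl, and Sgall~\cite{PRS97}.

\subsection{Notation and Preliminaries}\label{sec:prelim}

Graphs are simple and undirected. As in~\cite{RT25,RT26}, the IDs are $1,\dots,n$, and all nodes know $n$. We may assume that $n$ is sufficiently large. We also assume that $n=2^r$: otherwise we add fewer than $n$ isolated nodes, whose sketches the referee can compute itself. We identify the node set with $V=\F^r$. For $c,u\in\F^r$, we write $cu$ for the coordinatewise product and $|c|$ for the Hamming weight. The all-ones vector is $\one$, the indicator vector of $S\subseteq V$ is $\one_S$, and $\bar S=V\setminus S$.

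In all our algorithms, the referee finds the lexicographically first graph $G'$ that would have produced the received sketches, and answers according to $G'$. It therefore suffices to compare two arbitrary graphs $G$ and $G'$ with the same sketches. Throughout, $H=A_{G'}-A_G$ is the difference of their adjacency matrices. It is symmetric with entries in $\{-1,0,1\}$. For $X,Y\subseteq V$, we write
\[
H(X,Y)=\sum_{u\in X}\sum_{v\in Y}H(u,v).
\]

We fix the following parameters. Let
\[
\theta=\log_2\frac{1+3\sqrt2}{4}<0.391,
\]
let $K=2^b$ be the largest power of two with
\begin{equation}\label{eq:K}
12K^{9/2}\le n^{1/2-\theta},
\end{equation}
and let $\ell=n/K$. Then $K=\Theta(n^{(1-2\theta)/9})$, and
\begin{equation}\label{eq:ell}
\ell=\Theta\bigl(n^{(8+2\theta)/9}\bigr)=O(n^{0.9758}).
\end{equation}
In particular, $\ell\log^2n=O(n^{0.976})$.

\subsection{Roadmap}

Section~\ref{sec:blocks} constructs the blocks and shows how they move a query to other nodes. Section~\ref{sec:rect} adds the samples and proves Theorem~\ref{thm:rect}. Section~\ref{sec:linear} introduces the two linear sketches that remove the additive error. Theorems~\ref{thm:main}--\ref{thm:k} are proved in Section~\ref{sec:combining}, and Section~\ref{sec:conclusion} lists open problems.

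\section{The Block Structure}\label{sec:blocks}

The blocks are defined by a linear map $\mu\mapsto c_\mu$ from $\F^b$ to $\F^r$. For nonzero $\mu,\nu\in\F^b$, define
\[
t_{\mu\nu}=2^{|c_\nu|}+2^{\,r-|c_\mu c_\nu|}.
\]
We call a node $u$ \emph{exceptional} if $c_\mu u=0$ for some $\mu\ne0$.

\begin{lemma}\label{lem:map}
There is a linear map $\mu\mapsto c_\mu$ for which at most $\ell$ nodes are exceptional and
\begin{equation}\label{eq:sumt}
\sum_{\mu,\nu\ne0}\sqrt{t_{\mu\nu}}\le 6K^2n^{\theta}.
\end{equation}
\end{lemma}
\begin{proof}
Choose the linear map uniformly at random. For $\nu\neq0$, the vector $c_\nu$ is uniform, so
\[
\EE\bigl[2^{|c_\nu|/2}\bigr]=\EE\bigl[2^{(r-|c_\nu|)/2}\bigr]=\Bigl(\frac{1+\sqrt2}{2}\Bigr)^r\le n^\theta .
\]
Distinct nonzero $\mu$ and $\nu$ are linearly independent over $\F$, so $c_\mu$ and $c_\nu$ are independent. The coordinates of $c_\mu c_\nu$ are then independent and equal to $1$ with probability $1/4$, which gives
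\[
\EE\bigl[2^{(r-|c_\mu c_\nu|)/2}\bigr]=\Bigl(\frac14+\frac34\sqrt2\Bigr)^r=n^\theta .
\]
For $\mu=\nu$ we have $c_\mu c_\nu=c_\nu$, and the first display applies. Since $\sqrt{a+a'}\le\sqrt a+\sqrt{a'}$, the left-hand side of~\eqref{eq:sumt} has expectation at most $2K^2n^\theta$.

For $\mu\ne0$, the number of nodes $u$ with $c_\mu u=0$ is $2^{r-|c_\mu|}$, which has expectation $(3/2)^r\le n^{0.59}$. Hence the expected number of exceptional nodes is at most $Kn^{0.59}\le\ell/3$. By Markov's inequality, each of the two requirements fails with probability at most $1/3$.
\end{proof}

We fix such a map as part of the algorithm. If $u$ is not exceptional, then $\{c_\mu u:\mu\in\F^b\}$ is a subspace of $V$ with $K$ elements. Its $\ell$ cosets are the \emph{blocks of $u$}.

\begin{definition}[Balanced Matrix]\label{def:balanced}
A real matrix $H$ indexed by $V\times V$ is \emph{balanced} if it is symmetric and
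\begin{equation}\label{eq:balanced}
\sum_{\mu\in\F^b}H(u,\,v+c_\mu u)=0\qquad\text{for all }u,v\in V.
\end{equation}
\end{definition}

\begin{definition}[Test Sets]\label{def:test}
For a node $x$, nonzero $\mu,\nu\in\F^b$, and $X,Y\subseteq V$, let
\[
T^x_{\mu\nu}(X,Y)=\bigl\{\,y\in V:\ x+c_\nu y\in X\ \text{ and }\ c_\mu x+(\one+c_\mu c_\nu)y\in Y\,\bigr\}.
\]
We write $\mathcal T^x_{\mu\nu}$ for the family of all these sets, as $X$ and $Y$ range over the subsets of $V$.
\end{definition}

The next two lemmas are the core of the paper. The first rewrites an arbitrary query in terms of test sets, and the second says that each node has few test sets.

\begin{lemma}\label{lem:move}
If $H$ is balanced, then for all $X,Y\subseteq V$,
\[
H(X,Y)=\sum_{\mu,\nu\ne0}\ \sum_{x\in V}H\bigl(\{x\},\,T^x_{\mu\nu}(X,Y)\bigr).
\]
\end{lemma}
\begin{proof}
Separating the term $\mu=0$ in~\eqref{eq:balanced} gives
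\[
H(u,v)=-\sum_{\mu\ne0}H(u,\,v+c_\mu u).
\]
By symmetry, the same identity applied to row $y$ gives
\[
H(u,y)=-\sum_{\nu\ne0}H(u+c_\nu y,\,y).
\]
Substituting the second identity into the first, we obtain
\begin{equation}\label{eq:twosteps}
H(u,v)=\sum_{\mu,\nu\ne0}H\bigl(\pi_{\mu\nu}(u,v)\bigr),
\end{equation}
where $\pi_{\mu\nu}(u,v)=(x,y)$ is defined by $y=v+c_\mu u$ and $x=u+c_\nu y$. The map $\pi_{\mu\nu}$ is a bijection of $V\times V$, with inverse
\[
u=x+c_\nu y,\qquad v=y+c_\mu u=c_\mu x+(\one+c_\mu c_\nu)y .
\]
Thus $(x,y)\in\pi_{\mu\nu}(X\times Y)$ if and only if $y\in T^x_{\mu\nu}(X,Y)$. Summing~\eqref{eq:twosteps} over $(u,v)\in X\times Y$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:few}
For every node $x$ and all nonzero $\mu,\nu$, we have $|\mathcal T^x_{\mu\nu}|\le2^{t_{\mu\nu}}$.
\end{lemma}
\begin{proof}
As $y$ ranges over $V$, the vector $x+c_\nu y$ ranges over a set $I$ of size $2^{|c_\nu|}$. Since $\one+c_\mu c_\nu$ has weight $r-|c_\mu c_\nu|$, the vector $c_\mu x+(\one+c_\mu c_\nu)y$ ranges over a set $J$ of size $2^{r-|c_\mu c_\nu|}$. Neither $I$ nor $J$ depends on $X$ or $Y$. The set $T^x_{\mu\nu}(X,Y)$ is determined by $X\cap I$ and $Y\cap J$, for which there are $2^{|I|+|J|}=2^{t_{\mu\nu}}$ possibilities.
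\end{proof}

\section{Approximating All Rectangles}\label{sec:rect}

We first show that every neighborhood has a short sample that is accurate on all test sets of its node.

\begin{definition}[Representative Sample]
Let $x$ be a node and let $N\subseteq V$ be nonempty. A sequence $(y_1,\dots,y_\ell)\in N^\ell$ is a \emph{representative sample of $N$ for $x$} if, for all nonzero $\mu,\nu$ and all $T\in\mathcal T^x_{\mu\nu}$,
\begin{equation}\label{eq:sample}
\Bigl|\,|N\cap T|-\frac{|N|}{\ell}\,\bigl|\{i:y_i\in T\}\bigr|\,\Bigr|\le n\sqrt{t_{\mu\nu}/\ell}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:sample}
Every nonempty $N\subseteq V$ has a representative sample for every node $x$.
\end{lemma}
\begin{proof}
Draw $y_1,\dots,y_\ell$ independently and uniformly from $N$. Fix $\mu,\nu$ and put $t=t_{\mu\nu}$. By Hoeffding's inequality, the fraction of the $y_i$ that lie in a fixed set $T$ deviates from $|N\cap T|/|N|$ by more than $\sqrt{t/\ell}$ with probability at most $2e^{-2t}$. By Lemma~\ref{lem:few} and $|N|\le n$, the probability that~\eqref{eq:sample} fails for some $T\in\mathcal T^x_{\mu\nu}$ is at most $2^t\cdot2e^{-2t}\le2e^{-t}$. Moreover, $t\ge2^{|c_\nu|}+2^{r-|c_\nu|}\ge2\sqrt n$. The total failure probability is therefore at most $2K^2e^{-2\sqrt n}<1$.
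\end{proof}

The \emph{rectangle sketch} of a node $u$ consists of three parts:
\begin{enumerate}
\item[(R1)] the degree of $u$ and, for each exceptional node, one bit that says whether it is adjacent to $u$;
\item[(R2)] if $u$ is not exceptional, the number of neighbors of $u$ in each of its $\ell$ blocks;
\item[(R3)] if $u$ is not isolated, the lexicographically first representative sample of its neighborhood for $u$.
\end{enumerate}
The families $\mathcal T^u_{\mu\nu}$ do not depend on the graph, so $u$ can compute all three parts from its ID and its neighborhood. The sketch has $O(\ell\log n)$ bits.

\begin{lemma}\label{lem:rect}
If $G$ and $G'$ have the same rectangle sketches, then $|H(X,Y)|\le\ell^2$ for all $X,Y\subseteq V$.
\end{lemma}
\begin{proof}
We first check that $H$ is balanced. If $u$ is exceptional, then part (R1) of the sketch of $v$ gives $H(u,v)=H(v,u)=0$ for every $v$, so~\eqref{eq:balanced} holds. Otherwise, the left-hand side of~\eqref{eq:balanced} is the sum of row $u$ over one block of $u$, which is zero by (R2).

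Each node $x$ has the same degree in $G$ and $G'$. If the degree is zero, then row $x$ of $H$ vanishes. Otherwise, the same sample is representative for both neighborhoods of $x$. Applying~\eqref{eq:sample} to both of them, we get
\[
|H(\{x\},T)|\le2n\sqrt{t_{\mu\nu}/\ell}\qquad\text{for every }T\in\mathcal T^x_{\mu\nu}.
\]
By Lemma~\ref{lem:move}, inequality~\eqref{eq:sumt}, and $\ell=n/K$,
\[
|H(X,Y)|\le\frac{2n^2}{\sqrt\ell}\sum_{\mu,\nu\ne0}\sqrt{t_{\mu\nu}}
\le\frac{12K^2n^{2+\theta}}{\sqrt\ell}
=12K^{9/2}n^{\theta-1/2}\cdot\ell^2 .
\]
By~\eqref{eq:K}, this is at most $\ell^2$.
\end{proof}

\begin{restated}{Theorem~\ref{thm:rect}}\thmRect\end{restated}
\begin{proof}
Every node sends its rectangle sketch. By Lemma~\ref{lem:rect}, any graph that is consistent with the sketches gives the required counts up to an error of $\ell^2$. The stated bounds follow from~\eqref{eq:ell}.
\end{proof}

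\section{Linear Sketches for Sparse Differences}\label{sec:linear}

For $S\subseteq V$, let $F_S$ be the graph on $V$ whose edges are the pairs $\{u,v\}$ with $u\in S$, $v\in\bar S$, and $H(u,v)\ne0$. These are the edges of the cut that belong to exactly one of $G$ and $G'$. We write $|F_S|$ for their number, and $F_S-Z$ for the graph that remains after deleting a set $Z$ of nodes.

We now describe two sketches, with integer parameters $p$ and $q$, that constrain $F_S$ when it is sparse. If a parameter exceeds $n$, each node sends its whole neighborhood instead. This is within the stated lengths and forces $H=0$, so we may assume that $p,q\le n$.

\subsection{The Parity Sketch}

The following lemma is proved by a union bound in Appendix~\ref{app:code}.

\newcommand{\lemCode}{For every $2\le p\le n$, there are matrices $P,Q\in\F^{n\times m}$ with $m=O(p\log n)$ that have the following property. Suppose that $M\in\F^{n\times n}$ satisfies $P\tr MQ=0$, and let $M_0$ be obtained from $M$ by deleting the rows and columns indexed by a set $Z$ with $|Z|\le p$. If $M_0$ has at most $p$ ones in each row and each column, and at most $p^2$ ones in total, then $M_0=0$.}
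\begin{lemma}\label{lem:code}\lemCode\end{lemma}

Let $a_u\in\{0,1\}^V$ be the indicator vector of the neighborhood of $u$. The \emph{$p$-parity sketch} of $u$ consists of $P\tr a_u$ and $Q\tr a_u$, computed over $\F$. It has $O(p\log n)$ bits.

\begin{lemma}\label{lem:cover}
Suppose that $G$ and $G'$ have the same $p$-parity sketches, and let $S,Z\subseteq V$ with $|Z|\le p$. If $F_S-Z$ has maximum degree at most $p$ and at most $p^2/2$ edges, then it has no edges.
\end{lemma}
\begin{proof}
We work over $\F$. Equality of the sketches means that $HP=HQ=0$. Let $D$ be the diagonal matrix with diagonal $\one_S$, and let $M=DH+HD$. Then $M(u,v)=(\one_S(u)+\one_S(v))H(u,v)$, so $M$ is the adjacency matrix of $F_S$. Since $H$ is symmetric,
\[
P\tr MQ=P\tr D(HQ)+(HP)\tr DQ=0 .
\]
The claim follows from Lemma~\ref{lem:code}.
\end{proof}

\subsection{The Counting Sketch}

Lemma~\ref{lem:cover} says nothing about the edges incident to $Z$. To control them, we use the restricted isometry property of random sign matrices.

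\begin{lemma}[Baraniuk, Davenport, DeVore, and Wakin~{\cite[Section~5]{BDDW08}}]\label{lem:rip}
For every $1\le q\le n$, there is a matrix $\Phi\in\{-1,1\}^{m\times n}$ with $m=O(q\log n)$ such that
\[
\tfrac12\|z\|_2\le m^{-1/2}\|\Phi z\|_2\le\tfrac32\|z\|_2
\]
for every $z\in\R^n$ with at most $q$ nonzero entries.
\end{lemma}

The \emph{$q$-counting sketch} of $u$ consists of the degree of $u$ and the integer vector $\Phi a_u$. It has $O(q\log^2n)$ bits. If $G$ and $G'$ have the same $q$-counting sketches, then, over the reals,
\begin{equation}\label{eq:kernel}
H\one=0\qquad\text{and}\qquad\Phi H=0 .
\end{equation}
For $h\in\R^V$, we write $h_Z$ for the vector that agrees with $h$ on $Z$ and is zero elsewhere.

\begin{lemma}\label{lem:nsp}
If $\Phi h=0$ and $|Z|\le q$, then $\|h_Z\|_1\le3\sqrt{|Z|/q}\;\|h\|_1$.
\end{lemma}
\begin{proof}
Sort the coordinates of $h$ by decreasing absolute value, and split them into consecutive groups $B_0,B_1,\dots$ of size $q$, where the last group may be smaller. For $j\ge1$, every entry in $B_j$ has absolute value at most $\|h_{B_{j-1}}\|_1/q$, and hence $\|h_{B_j}\|_2\le\|h_{B_{j-1}}\|_1/\sqrt q$. Since $\Phi h_{B_0}=-\sum_{j\ge1}\Phi h_{B_j}$, Lemma~\ref{lem:rip} yields
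\[
\|h_{B_0}\|_2\le3\sum_{j\ge1}\|h_{B_j}\|_2\le3\|h\|_1/\sqrt q .
\]
Finally, $\|h_Z\|_1\le\sqrt{|Z|}\,\|h_Z\|_2\le\sqrt{|Z|}\,\|h_{B_0}\|_2$.
\end{proof}

The next consequence is needed only for vertex connectivity. Let $W\subseteq\R^V$ be the span of $\one$ and the rows of $\Phi$.

\begin{lemma}\label{lem:positive}
For every $Z\subseteq V$ with $|Z|\le q/64$, there is a vector $w\in W$ that is zero on $Z$ and strictly positive on $\bar Z$.
\end{lemma}
\begin{proof}
Suppose not. Gordan's theorem of the alternative states that a subspace of $\R^d$ either contains a strictly positive vector or is orthogonal to a nonzero nonnegative vector. Applied to the subspace $W\cap\R^{\bar Z}$ of $\R^{\bar Z}$, it gives a nonzero $g\ge0$ that is supported on $\bar Z$ and lies in $(W\cap\R^{\bar Z})^\perp=W^\perp+\R^Z$. So there is $h\in W^\perp$ with $h_{\bar Z}=g$. The entries of $h$ sum to zero, which implies that $\|h_Z\|_1\ge\|g\|_1$, and thus $\|h_Z\|_1\ge\frac12\|h\|_1>0$. But $\Phi h=0$, so Lemma~\ref{lem:nsp} gives $\|h_Z\|_1\le\frac38\|h\|_1$, a contradiction.
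\end{proof}

\section{Combining the Pieces}\label{sec:combining}

Together, the three sketches turn the additive guarantee of Lemma~\ref{lem:rect} into a relative one.

\begin{lemma}\label{lem:relative}
Let $\eta\in(0,1/2]$, $p\ge2\ell/\eta$, and $q\ge64\ell/\eta^2$. If $G$ and $G'$ have the same rectangle sketches, $p$-parity sketches, and $q$-counting sketches, then for every $S\subseteq V$,
\[
\bigl|\,|\partial_{G'}S|-|\partial_GS|\,\bigr|=|H(S,\bar S)|\le\eta\,|F_S| .
\]
\end{lemma}
\begin{proof}
Write $F=F_S$. If $|F|\ge\ell^2/\eta$, the claim follows from Lemma~\ref{lem:rect}. So assume that $|F|<\ell^2/\eta$, and let $Z$ be the set of nodes whose degree in $F$ exceeds $2\ell/\eta$. The degrees in $F$ sum to $2|F|$, and hence
\begin{equation}\label{eq:Z}
|Z|\le\eta|F|/\ell\le\ell .
\end{equation}
The graph $F-Z$ has maximum degree at most $2\ell/\eta\le p$ and at most $\ell^2/\eta\le p^2/2$ edges. By Lemma~\ref{lem:cover}, every edge of $F$ has an endpoint in $Z$. With $Z_1=Z\cap S$ and $Z_2=Z\cap\bar S$, it follows that
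\begin{equation}\label{eq:incl}
H(S,\bar S)=H(Z_1,\bar S)+H(S,Z_2)-H(Z_1,Z_2).
\end{equation}

Let $h=H\one_S$. By~\eqref{eq:kernel}, we have $\Phi h=0$, and every row of $H$ sums to zero. Therefore
\[
h_v=H(S,\{v\})\quad\text{for }v\in\bar S,\qquad\qquad h_u=-H(\{u\},\bar S)\quad\text{for }u\in S .
\]
In particular, the absolute value of each entry of $h$ is at most the degree of that node in $F$, so $\|h\|_1\le2|F|$. Lemma~\ref{lem:nsp} now bounds the first two terms of~\eqref{eq:incl}:
\[
|H(Z_1,\bar S)|+|H(S,Z_2)|\le\|h_Z\|_1\le3\sqrt{\ell/q}\cdot2|F|\le\tfrac34\eta|F| .
\]
For the third term, the two inequalities in~\eqref{eq:Z} give
\[
|H(Z_1,Z_2)|\le\tfrac14|Z|^2\le\tfrac14\,\ell\cdot\eta|F|/\ell=\tfrac14\eta|F| .
\]
Adding these bounds proves the lemma.
\end{proof}

With the smallest admissible $p$ and $q$, the three sketches have total length
\begin{equation}\label{eq:length}
O(\ell\log n+p\log n+q\log^2n)=O(\ell\log^2n/\eta^2)=O(n^{0.976}/\eta^2).
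\end{equation}

\subsection{Connectivity and Cuts}

\begin{restated}{Theorem~\ref{thm:main}}\thmMain\end{restated}
\begin{proof}
The nodes send the sketches of Lemma~\ref{lem:relative} for $\eta=1/2$, whose length is given by~\eqref{eq:length}. Suppose that $\partial_GS=\emptyset$. Then $F_S$ consists of the edges in $\partial_{G'}S$, and the lemma gives $|\partial_{G'}S|\le\frac12|\partial_{G'}S|$. Hence $\partial_{G'}S=\emptyset$. The same holds with $G$ and $G'$ exchanged. Two graphs with the same empty cuts have the same connected components.
\end{proof}

\begin{restated}{Theorem~\ref{thm:cuts}}\thmCuts\end{restated}
\begin{proof}
Use Lemma~\ref{lem:relative} with $\eta=\eps/3$, and let $G'$ be the graph found by the referee. Since $|F_S|\le|\partial_GS|+|\partial_{G'}S|$, the lemma implies that
\[
\frac{1-\eta}{1+\eta}\,|\partial_GS|\le|\partial_{G'}S|\le\frac{1+\eta}{1-\eta}\,|\partial_GS| .
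\]
For $\eps\le1$, both factors lie in $[1-\eps,1+\eps]$.
\end{proof}

\subsection{Higher Connectivity}

\begin{restated}{Theorem~\ref{thm:k}}\thmK\end{restated}
\begin{proof}
\emph{Edge connectivity.} Use Lemma~\ref{lem:relative} with $\eta=1/3$, $p=6\ell+3k$, and $q=576\ell$. The messages have $O(n^{0.976}+k\log n)$ bits. Let $|\partial_GS|<k$, and put
\[
f^+=|\partial_{G'}S\setminus\partial_GS|,\qquad f^-=|\partial_GS\setminus\partial_{G'}S|<k .
\]
The lemma gives $f^+-f^-\le(f^++f^-)/3$, that is, $f^+\le2f^-$. Hence $|F_S|=f^++f^-<3k\le p$. Lemma~\ref{lem:cover} with $Z=\emptyset$ shows that $F_S$ has no edges, so $\partial_{G'}S=\partial_GS$. By symmetry, the sketches determine all cuts with fewer than $k$ edges, and in particular whether the graph is $k$-edge connected.

\medskip
\emph{Vertex connectivity.} The nodes send the three sketches with $p=2\ell+k$ and $q=64p$, which takes $O(n^{0.976}+k\log^2n)$ bits. We show that $G-U$ and $G'-U$ have the same components for every set $U$ of fewer than $k$ nodes. Let $(S_1,S_2)$ be a partition of $V\setminus U$ such that $G$ has no edge between $S_1$ and $S_2$. By symmetry, it suffices to show that $G'$ has none either.

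The edges of $G'$ between $S_1$ and $S_2$ form the graph $F=F_{S_1}-U$. By Lemma~\ref{lem:rect}, we have $|F|=H(S_1,S_2)\le\ell^2$. So the set $Z$ of nodes with degree more than $\ell$ in $F$ has size at most $2\ell$. Lemma~\ref{lem:cover}, applied to the cut $S_1$ and the deleted set $Z\cup U$, shows that every edge of $F$ has an endpoint in $Z$.

For $i=1,2$, Lemma~\ref{lem:positive} provides a vector $w_i\in W$ that is zero on $(Z\cap S_i)\cup U$ and positive elsewhere. By~\eqref{eq:kernel} and the symmetry of $H$, we have $Hw_1=Hw_2=0$. Consequently,
\[
\sum_{u\in S_1}\sum_{v\in V}H(u,v)\bigl(w_2(u)w_1(v)-w_1(u)w_2(v)\bigr)=0 .
\]
The terms with $v\in S_1$ cancel in pairs, because $H$ is symmetric and the factor in parentheses is antisymmetric. The terms with $v\in U$ vanish. What remains is a sum over the edges $\{u,v\}$ of $F$, with $u\in S_1$, $v\in S_2$, and $H(u,v)=1$. For each such edge, $w_1(u)w_2(v)=0$ because $u$ or $v$ lies in $Z$, whereas $w_2(u)w_1(v)>0$. All remaining terms are thus positive, so $F$ has no edges.
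\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}

Together with~\cite{RT26}, Theorem~\ref{thm:main} places the deterministic sketch length of connectivity between $\Omega(n^{1/3})$ and $O(n^{0.976})$. We do not expect our exponent to be optimal.

\begin{problem}
What is the right exponent for deterministic connectivity in the distributed sketching model?
\end{problem}

Our sketches can certify that a cut contains many edges without identifying any of them. Like the algorithm of~\cite{HL26}, they therefore leave open the search version of the question, which was raised in~\cite{HKTZZ19}.

\begin{problem}
Can a spanning forest be computed deterministically with messages of $o(n)$ bits?
\end{problem}

Finally, our fixed matrices come from the probabilistic method, and both the samples and the referee's graph are found by exhaustive search.

\begin{problem}
Is there an explicit deterministic connectivity algorithm with messages of $n^{1-\Omega(1)}$ bits in which the nodes and the referee run in polynomial time?
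\end{problem}

\appendix
\section{Proof of Lemma~\ref{lem:code}}\label{app:code}

\begin{restated}{Lemma~\ref{lem:code}}\lemCode\end{restated}
\begin{proof}
Let $m=2p+3+\lceil5p\log_2(n+1)\rceil$, and choose $P$ and $Q$ independently and uniformly at random. A \emph{candidate} is a pair $(Z,M_0)$, where $|Z|\le p$ and $M_0$ is a nonzero matrix indexed by $\bar Z\times\bar Z$ that satisfies the sparsity conditions of the lemma. Its \emph{level} is $j=\min\{\rank M_0,p\}\ge1$. A candidate is \emph{bad} if $M_0$ extends to an $n\times n$ matrix $M$ with $P\tr MQ=0$. We show that, with positive probability, no candidate is bad.

\medskip
\emph{The number of candidates of level $j$.} There are at most $(n+1)^p$ choices for $Z$. If $j<p$, then $M_0$ has rank $j$ and contains a nonsingular $j\times j$ submatrix $M_0[I,J]$. In this case
\[
M_0=M_0[\cdot,J]\;M_0[I,J]^{-1}\,M_0[I,\cdot],
\]
so $M_0$ is determined by $j$ rows and $j$ columns. The index and the content of one row or column can be chosen in at most $n(n+1)^p\le(n+1)^{2p}$ ways, which leaves at most $(n+1)^{4pj}$ choices for $M_0$. If $j=p$, we list the positions of the ones, which gives at most $(n^2+1)^{p^2}\le(n+1)^{2pj}$ choices. In both cases, there are at most $(n+1)^{5pj}$ candidates of level $j$.

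\medskip
\emph{The probability that a candidate of level $j$ is bad.} Condition on the submatrices $P_Z$ and $Q_Z$ formed by the rows in $Z$. Their kernels have dimension at least $m-p$. Fix matrices $P_1,Q_1\in\F^{m\times(m-p)}$ of full column rank with $P_ZP_1=Q_ZQ_1=0$. The rows in $Z$ of $PP_1$ and $QQ_1$ are zero. Hence, if the candidate is bad, then
\[
(P_{\bar Z}P_1)\tr M_0\,(Q_{\bar Z}Q_1)=0 .
\]
Write $M_0=U_1U_2\tr$, where $U_1$ and $U_2$ each have $\rho=\rank M_0$ linearly independent columns. Then $B=U_1\tr P_{\bar Z}P_1$ and $C=U_2\tr Q_{\bar Z}Q_1$ are independent uniform $\rho\times(m-p)$ matrices, and the last display says that $B\tr C=0$.

Expose the first $j\le p$ rows of $B$ one at a time. Each lies in the span of the preceding rows with probability at most $2^{p-(m-p)}$. So these rows have rank $i$ with probability at most $\binom ji2^{-(m-2p)(j-i)}$. Given any such $B$, each of the $m-p$ columns of $C$ independently lies in the kernel of $B\tr$ with probability $2^{-\rank B}\le2^{-i}$. The candidate is therefore bad with probability at most
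\[
\sum_{i=0}^j\binom ji2^{-(m-2p)(j-i)}\,2^{-(m-p)i}\le2^{-(m-2p-1)j}.
\]

By the choice of $m$, the probability that some candidate is bad is at most
\[
\sum_{j\ge1}(n+1)^{5pj}\,2^{-(m-2p-1)j}\le\sum_{j\ge1}4^{-j}<1 .\qedhere
\]
\end{proof}

\end{document}
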